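# The Lichtenbaum–Quillen property for regular ring spectra, with and without involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lichtenbaum–Quillen part of the redshift conjecture for regular ring spectra. If $R$ is a regular connective $\mathbb E_1$-ring of fp-type $n$, then $\mathrm{TC}(R)$ has fp-type at most $n+1$. The same method proves the Ausoni–Rognes Lichtenbaum–Quillen conjecture for the algebraic K-theory of Lubin–Tate theory, at every height and every prime. It also gives the corresponding theorem for Real topological cyclic homology of regular ring spectra with anti-involution. This applies to $\mathrm{BP}_{\mathbb R}\langle n\rangle$ for every $n$, where we also prove a homotopy limit theorem.

## 1. Introduction

Fix a prime $p$. Finite spectra are $p$-local, $\mathrm{TC}$ and $\mathrm{TCR}$ are $p$-completed, and $T(i)$ is a $v_i$-telescope. A spectrum is *$\pi$-finite* if the sum of its homotopy groups is a finite $p$-group. A bounded below spectrum $Y$ has *fp-type at most $h$* if $U\otimes Y$ is $\pi$-finite for $U$ finite of type $h+1$.

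Following [BHLS], $Y$ is *asymptotically $L_h^f$-local* if $U\otimes Y$ is bounded above for one, hence every, such $U$. Equivalently, $Y_{(p)}\to L_h^fY_{(p)}$ is an isomorphism on homotopy groups in high degrees.

Rognes [Ro] and Ausoni–Rognes [AR08] conjectured that $K(R)$ and $\mathrm{TC}(R)$ are asymptotically $L_{n+1}^f$-local for suitably finite ring spectra $R$ of height $n$. For $n=0$ this is a form of the classical Lichtenbaum–Quillen conjecture.

### Previous results

At positive height the conjecture has been proved for particular families of rings:

- the Adams summand at $p\ge5$, by Ausoni–Rognes [AR02];
- $\mathbb E_3$-$\mathrm{MU}$-algebra forms of $\mathrm{BP}\langle n\rangle$, by Hahn–Wilson [HW], extended to $\mathbb E_1$-$\mathrm{MU}$-algebra forms by Angelini-Knoll [AK];
- $\mathrm{ko}$ [AKAR] and Morava K-theory [AKHW];
- $\mathrm{BP}\langle n\rangle^{hp^k\mathbb Z}$ for large $k$, and the $K(1)$-local sphere at $p\geq5$, by Burklund–Hahn–Levy–Schlank [BHLS].

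Angelini-Knoll, Kong and Quigley ask whether a Real analogue holds for all regular $C_2$-commutative ring spectra [AKKQ, §1.1.5]. They formulate it on the associated graded of their motivic filtration and prove it for $\mathrm{BP}_{\mathbb R}\langle n\rangle$ with $n\le2$. They expect the statement for $\mathrm{TCR}$ itself to hold for all $n$ [AKKQ, §9.6]. Quinn–Zhu [QZ] have since constructed the $\mathbb E_\sigma$-structures needed to state this.

### New results

We use two versions of regularity, modelled on that of Barwick–Lawson [BL].

**Definition 1.1.** Let $n\ge0$. A connective $\mathbb E_1$-ring $R$ is *regular of height $\le n$* if $V\otimes R$ is bounded above for $V$ finite of type $n+1$, and one of the following holds.

- **(F)** Each $\pi_i(R/p)$ is finite, and the semisimple ring $k=(\pi_0R/p)/\mathrm{rad}$ is perfect as a left $R$-module.
- **(N)** $R$ is an $\mathbb E_\infty$-ring. The ring $A=\pi_0R$ is $p$-torsion-free, excellent, regular and Noetherian, and $A/p$ is finite over its subring of $p$-th powers. Each $\pi_iR$ is finitely generated over $A$, and $A$ is a perfect $R$-module.

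Condition (F) holds whenever $\pi_*R$ is polynomial on finitely many positive-degree generators over $\mathbb Z_{(p)}$, $\mathbb Z_p$ or $\mathbb F_p$. It also holds for $\mathrm{ko}$ and $\mathrm{tmf}$. It requires neither commutativity nor an $\mathrm{MU}$-algebra structure.

**Theorem A.** *Let $R$ be regular of height $\le n$.*

1. *For $V$ finite of type $\ge n+1$, the Frobenius $V\otimes \mathrm{THH}(R)\to V\otimes\mathrm{THH}(R)^{tC_p}$ has bounded above fibre.*
2. *$\mathrm{TC}(R)$ is asymptotically $L_{n+1}^f$-local. In case (F) it has fp-type at most $n+1$.*
3. *If $\pi_0R$ is commutative and $p$-complete, then (2) also holds for $K(R)$.*

Regularity cannot be dropped, as $\mathbb F_p[x]/x^2$ shows. If $R$ is an $\mathbb E_\infty$-ring of height exactly $n\geq1$, the height $n+1$ is optimal by [BSY].

**Theorem B.**

1. *Let $E_n$ be the Lubin–Tate spectrum of a formal group of height $n\ge1$ over a perfect field of characteristic $p$. Then $K(E_n)$ is asymptotically $L_{n+1}^f$-local. Thus, for $V$ of type $n+1$ with $v_{n+1}$-self map $v$, the map*
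$$V\otimes K(E_n)\longrightarrow v^{-1}V\otimes K(E_n)$$
*is an isomorphism on homotopy groups in high degrees.*
2. *$K(L_{K(1)}\mathbb S)$ is asymptotically $L_2^f$-local at every prime.*

To our knowledge, (1) is new for all $n\ge2$, and (2) is new for $p=2,3$.

For the Real theorem let $p=2$ and $G=\mathbb Z/2$. A genuine $G$-spectrum is called bounded above, degreewise finite, or $\pi$-finite if its underlying spectrum and its genuine fixed points both are. The $\pi$-finite $G$-spectra form the thick subcategory generated by the $RO(G)$-suspensions of $H\underline{\mathbb F}_2$. A ring spectrum with anti-involution is an $\mathbb E_\sigma$-algebra in genuine $G$-spectra.

**Theorem C.** *Let $R$ be a connective ring spectrum with anti-involution whose underlying ring satisfies (F). Suppose that the $G$-spectrum $V\otimes R$ is $\pi$-finite for a finite spectrum $V$ of type $n+1\geq 1$.*

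1. *The Real cyclotomic Frobenius of $V\otimes\mathrm{THR}(R)$ has bounded above fibre.*
2. *$U\otimes \mathrm{TCR}(R)$ is $\pi$-finite for every finite $G$-spectrum $U$ whose underlying spectrum has type $\ge n+2$.*
3. *If $R$ is an $\mathbb E_\sigma$-$\mathrm{MU}_{\mathbb R}$-algebra, then $\mathrm{TCR}(R)^G\to \mathrm{TC}(R)^{hG}$ is an isomorphism on homotopy groups in high degrees.*

*All three statements apply to $\mathrm{BP}_{\mathbb R}\langle n\rangle$, for every $n\geq0$ and every $\mathbb E_\sigma$-$\mathrm{MU}_{\mathbb R}$-algebra structure.*

This answers the spectrum-level form of the question in [AKKQ], with regularity as in (F). We do not treat its motivically graded form. We also make no claim about Real K-theory itself, which would require the Real Dundas–Goodwillie–McCarthy theorem announced by Harpaz–Nikolaus–Shah.

### Method

As in [HW], we prove a Segal conjecture and show that the canonical map vanishes in high degrees. As in [BHLS], the vanishing comes from nilpotence of an Euler class on the Tate construction. There are two new steps.

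The first is a dévissage (§4). In case (F), on each finite $p$-subgroup of the circle, $V\otimes\mathrm{THH}(R)$ is finitely built from $\mathrm{THH}(\mathbb F_p)$ and induced spectra. This uses THH with coefficients and its trace property, which go back to Dennis–Waldhausen and Lindenstrauss–McCarthy; see [KMN].

The dévissage is not uniform in the subgroup, so it gives no direct information about the circle action. The second step (§3) shows that the single subgroup $C_{p^2}$ suffices after tensoring with a finite complex of very large type. Purity in K-theory then lowers the type to $n+2$.

## 2. Preliminaries

We treat two settings together.

- In the *classical setting*, $p$ is arbitrary, $G=1$ and $\Gamma=\mathbb T$ is the circle. We write $X(R)=\mathrm{THH}(R)$.
- In the *Real setting*, $p=2$, $G=\mathbb Z/2$ and $\Gamma=\mathbb T\rtimes G=O(2)$. We write $X(R)=\mathrm{THR}(R)$. The symbols $\mathbb Z$ and $\mathbb F_p$ denote the Eilenberg–Mac Lane spectra of the constant Mackey functors.

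Put $\Gamma_m=C_m\rtimes G$. Let $\mathcal F$ be the family of subgroups of $\Gamma$ that meet $\mathbb T$ trivially. Each is conjugate to a subgroup of $G$. Ordinary spectra are regarded as equivariant spectra by inflation.

Let $\lambda=\mathbb C$ be the standard representation, and let $\lambda^p$ be its pullback along $\Gamma\to\Gamma/C_p\cong\Gamma$. Then $E\mathcal F=S(\infty\lambda)$ and $S(\lambda^p)=\Gamma/\Gamma_p$. Write
$$a:S^0\to S^{\lambda},\qquad b:S^0\to S^{\lambda^p}$$
for the Euler classes. The map $a$ is null on each subgroup in $\mathcal F$, and $b$ is null on $\Gamma_p$.

The *completion* of a genuine $\Gamma$-spectrum $Y$ is $\widehat Y=F(E\mathcal F_+,Y)$. A map of complete objects is an equivalence if it is one on $G$. Complete $\Gamma$-spectra are spectra with circle action in the classical setting, and the $G$-spectra with twisted circle action of [QS] in the Real setting. Put
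$$Y^{h\mathbb T}=\widehat Y^{\,\mathbb T},\qquad Y^{tC_p}=\text{the completion of }(S^{\infty\lambda}\otimes\widehat Y)^{C_p}.$$
The first is a $G$-spectrum. The second is a $\Gamma$-spectrum via $\Gamma/C_p\cong\Gamma$. The same formula takes $\Gamma_{p^j}$-spectra to $\Gamma_{p^{j-1}}$-spectra, compatibly with restriction.

The functor $(-)^{tC_p}$ is exact and lax monoidal. It inverts $a$ and commutes with tensoring with finite $\Gamma/C_p$-spectra. There is a natural map $\mathrm{can}:Y^{h\mathbb T}\to(Y^{tC_p})^{h\mathbb T}$.

For a complete $\Gamma$-spectrum $X$ with a map $\varphi:X\to X^{tC_p}$, put
$$\mathrm{TC}(X)=\mathrm{fib}\big(\varphi^{h\mathbb T}-\mathrm{can}:X^{h\mathbb T}\to (X^{tC_p})^{h\mathbb T}\big).$$
The Frobenius of $X(R)$ is induced by $X(R)\simeq\Phi^{C_p}X(R)\to X(R)^{tC_p}$. Suppose that $V$ is a torsion finite spectrum and that $V\otimes X(R)$ is bounded below. Then this formula, applied to the completion of $V\otimes X(R)$, computes $V\otimes \mathrm{TC}(R)$ in the classical setting [NS] and $V\otimes\mathrm{TCR}(R)$ in the Real setting [QS].

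We use the following known facts about $X_0=X(\mathbb F_p)$.

**Proposition 2.1.**

1. *As a $G$-spectrum, $X_0\simeq\bigoplus_{j\ge0}S^{j\lambda}\otimes\mathbb F_p$. The Frobenius inverts the polynomial generator $\mu$, so it is the inclusion into $X_0^{tC_p}\simeq\bigoplus_{j\in\mathbb Z}S^{j\lambda}\otimes\mathbb F_p$.*
2. *$\widehat X_0$ is an algebra over $\mathbb Z$ with trivial circle action.*
3. *$\pi_0^{\Gamma_{p^2}}X_0=\mathbb Z/p^3$.*

For the classical setting see [HM] and [NS, §IV.4]. In the Real setting, (1) and (2) are in [DMPR] and [AKKQ, §§9.2–9.3], and (3) is the Witt vector calculation of [DMP].

Let $m\in\{p,p^2\}$. Let $\mathcal I_m$ be the thick subcategory of genuine $\Gamma_m$-spectra generated by all spectra induced from subgroups not containing $C_m$. It is a tensor ideal.

Call an equivariant spectrum $Z$ *nilpotent* if $a^c\otimes Z:Z\to S^{c\lambda}\otimes Z$ is null for some $c$. Nilpotent objects form a thick tensor ideal.

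**Definition 2.2.** A $\Gamma_p$-spectrum $Y$ is *good* if the $G$-spectrum
$$\delta(Y)=\mathrm{fib}(\Phi^{C_p}Y\to Y^{tC_p})$$
is bounded above. A $\Gamma_{p^2}$-spectrum $Y$ is *good* if the $\Gamma_p$-spectrum $Y^{tC_p}$ is nilpotent.

**Lemma 2.3.** *For $m\in\{p,p^2\}$, the good $\Gamma_m$-spectra form a thick subcategory containing $\mathcal I_m$, $X_0$ and $G_+\otimes X_0$. For $m=p^2$ it contains every $X_0$-module.*

*Proof.* Thickness follows from exactness. Both $\Phi^{C_p}$ and $(-)^{tC_p}$ kill spectra induced from subgroups in $\mathcal F$. Together with Proposition 2.1(1), this settles $m=p$.

Let $m=p^2$. If $Y$ is induced from $H$ with $H\cap\mathbb T=C_p$, then $Y^{tC_p}$ is induced from $H/C_p\in\mathcal F$. So $a$ is null on it.

Now let $Y$ be an $X_0$-module. We have $b=\psi a$, where $\psi:S^\lambda\to S^{\lambda^p}$ is the $p$-th power map. The Thom isomorphisms for the complex or Real orientation of $\mathbb Z$ identify $\psi\otimes\widehat{\mathbb Z}$ with an element of $\pi_0^\Gamma\widehat{\mathbb Z}=\mathbb Z$. This element is the underlying degree $p$.

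By Proposition 2.1(2) and (3), it follows that $b^3\otimes\widehat Y$ is null. Since $b$ is the inflation of the class $a$ of $\Gamma/C_p$, the map $a^3\otimes Y^{tC_p}$ is null. ∎

## 3. From a finite subgroup to the circle

**Theorem 3.1.** *Let $X$ be a complete $\Gamma$-spectrum with a map $\varphi:X\to X^{tC_p}$. Suppose that*

1. *the fibre of $\varphi$ is bounded above as a $G$-spectrum, and*
2. *the restriction of $X^{tC_p}$ to $\Gamma_p$ is nilpotent.*

*Then $W\otimes\mathrm{TC}(X)$ is bounded above for some nonzero torsion finite spectrum $W$. If the $G$-spectra $X$ and $X^{tC_p}$ are degreewise finite, then so is $W\otimes \mathrm{TC}(X)$.*

We start with a standard Adams vanishing line.

**Lemma 3.2.** *For every $q\geq 1$ there are a nonzero torsion finite spectrum $W$ and a tower $W=W_0\leftarrow W_1\leftarrow\cdots$ such that $W_s$ is $qs$-connective and each cofibre $W_s/W_{s+1}$ is an $H\mathbb F_p$-module.*

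*Proof.* Let $\mathcal A$ be the Steenrod algebra. Choose $r$ so that $\mathcal A(r)=\mathcal A$ in degrees $\le q$. Mitchell [Mi] constructs a nonzero finite complex $W$ whose mod $p$ cohomology is free over $\mathcal A(r)$. We take it connective. It is torsion because its Bockstein homology vanishes.

Suppose that $W_s$ is $qs$-connective, has finite homotopy groups, and has $\mathcal A(r)$-free cohomology. The action map
$$\mathcal A\otimes_{\mathcal A(r)}H^*W_s\to H^*W_s$$
is a surjection from a free $\mathcal A$-module, and it is bijective in degrees $\le qs+q$. Realize it by a map from $W_s$ to an $H\mathbb F_p$-module, and let $W_{s+1}$ be the fibre.

The kernel of the action map is $H^*\Sigma W_{s+1}$. It vanishes in degrees $\le qs+q$. It is $\mathcal A(r)$-free because the surjection splits over $\mathcal A(r)$. This continues the induction. ∎

**Lemma 3.3.** *Let $Y$ be an ordinary $H\mathbb F_p$-module, inflated to $\Gamma$. Then $b^2\otimes\widehat Y$ is null.*

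*Proof.* Let $h$ be the inflation of the ordinary spectrum $H\mathbb F_p$. It suffices to show that $b^2=0$ in the $h$-cohomology of $E\mathcal F$.

The restriction of $b$ to $E\Gamma$ is the mod $p$ Euler class of $\lambda^p$ in $H^*(B\Gamma)$. This class vanishes on $B\Gamma_p$. The map $H^*(B\Gamma)\to H^*(B\Gamma_p)$ is injective in both settings; note that $\Gamma_2=O(1)\times O(1)$ in the Real one. So $b$ comes from a class $y$ on the cofibre $C$ of $E\Gamma_+\to E\mathcal F_+$.

In the classical setting $C$ is contractible. In the Real setting the non-free locus of $S(\infty\lambda)$ is $\Gamma\times_{\Gamma_2}S(\mathbb R^\infty)$, so
$$C\simeq\Gamma_+\wedge_{\Gamma_2}\big(S(\mathbb R^\infty)_+\wedge\widetilde{E\Gamma}\big).$$
Since $b$ is null on $\Gamma_2$, we have $by=0$. Hence $b^2=0$. ∎

**Proposition 3.4.** *Let $Z$ be a complete $\Gamma$-spectrum whose restriction to $\Gamma_p$ is nilpotent. Then $W\otimes Z$ is nilpotent as a $\Gamma$-spectrum for some nonzero torsion finite spectrum $W$.*

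*Proof.* For maps $x,y$ from $S^0$ to representation spheres, say that *$x$ divides $y$ on $Y$* if $y\otimes Y$ factors through $x\otimes Y$. This relation is transitive, and it passes from $Y$ to the completed tensor product of $Y$ with any object. If $x$ divides $y$ on $Y$, then $x^j$ divides $y^j$ on $Y$, by replacing one factor at a time.

Choose $c$ such that $a^c\otimes Z$ is null on $\Gamma_p$. The cofibre sequence
$$(\Gamma/\Gamma_p)_+\to S^0\xrightarrow{b}S^{\lambda^p}$$
shows that $b$ divides $a^c$ on $Z$.

Take $W$ from Lemma 3.2 with $q=4c+1$. Let $w$ be the dimension of $W$, and put $s=w+2$ and $M=2sc$. Then
$$b^{2s}\text{ divides }a^M\text{ on }Z.\tag{3.1}$$

By Lemma 3.3, the map $b^2\otimes\widehat W_i$ lifts to $S^{2\lambda^p}\otimes\widehat W_{i+1}$. Hence $b^{2s}\otimes\widehat W$ factors through $S^{2s\lambda^p}\otimes\widehat W_s$. The $H$-fixed points of this spectrum are $qs$-connective for each $H\in\mathcal F$.

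The spectrum $S((M+1)\lambda)_+\otimes W$ is built from cells $(\Gamma/H)_+\otimes S^i$ with $H\in\mathcal F$ and
$$i\le 2M+1+w<qs.$$
So $b^{2s}\otimes\widehat W$ is null on it. By the cofibre sequence $S((M+1)\lambda)_+\to S^0\to S^{(M+1)\lambda}$,
$$a^{M+1}\text{ divides }b^{2s}\text{ on }\widehat W.\tag{3.2}$$

By (3.1) and (3.2), $a^{M+1}$ divides $a^M$ on $W\otimes Z$. Thus $a^M=\theta\circ a^M$, where $\theta$ is an endomorphism of $S^{M\lambda}\otimes W\otimes Z$ that factors through multiplication by $a$.

The map $\theta$ is null on $G$, so $1-\theta$ is an equivalence by completeness. Since $(1-\theta)\circ a^M=0$, the map $a^M\otimes W\otimes Z$ is null. ∎

*Proof of Theorem 3.1.* Apply Proposition 3.4 to $X^{tC_p}$ and replace $X$ by $W\otimes X$. Put $Z=X^{tC_p}$ and $F=\mathrm{fib}(\varphi)$. Now $a^M\otimes Z$ is null, and the homotopy Mackey functors of the $G$-spectrum $F$ vanish above some degree $d$.

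The functor $(-)^{h\mathbb T}$ preserves such upper bounds, by the cell structure of $E\mathcal F$. So for $i>d+2M+1$ the horizontal maps in the following square are isomorphisms:
$$\begin{array}{ccc}
\underline\pi_iX^{h\mathbb T}&\xrightarrow{\ \varphi\ }&\underline\pi_iZ^{h\mathbb T}\\
\downarrow{\scriptstyle a^M}&&\downarrow{\scriptstyle a^M}\\
\underline\pi_i(S^{M\lambda}\otimes X)^{h\mathbb T}&\xrightarrow{1\otimes\varphi}&\underline\pi_i(S^{M\lambda}\otimes Z)^{h\mathbb T}.
\end{array}$$
The right vertical map is zero, so the left one is too.

The map $\mathrm{can}$ factors through the left vertical map, because $\mathrm{can}$ is natural and $(-)^{tC_p}$ inverts $a$. So in these degrees $\mathrm{can}=0$ and $\varphi^{h\mathbb T}-\mathrm{can}$ is an isomorphism. Hence $\mathrm{TC}(X)$ is bounded above.

Now suppose that $X$ and $Z$, and hence $F$, are degreewise finite. Since $a^M\otimes Z$ is null, $Z$ is a retract of the function spectrum from $S(M\lambda)_+$ to $Z$. As $S(M\lambda)$ is a finite complex with isotropy in $\mathcal F$, the $G$-spectrum $Z^{h\mathbb T}$ is degreewise finite.

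Since $F$ is bounded above, each $\underline\pi_iF^{h\mathbb T}$ can be computed on some finite sphere $S(j\lambda)$, and is therefore finite. So $X^{h\mathbb T}$ and $\mathrm{TC}(X)$ are degreewise finite. ∎

## 4. Dévissage

Fix $m\in\{p,p^2\}$ and a thick subcategory $\mathcal T$ of genuine $\Gamma_m$-spectra containing $\mathcal I_m$. We use the norms of [HHR]. They are symmetric monoidal and preserve sifted colimits, so they preserve relative tensor products.

### Coefficients

In the classical setting put $N=N_e^{C_m}$. For an $\mathbb E_1$-ring $A$ and an $A$-bimodule $M$, define
$$\Theta^A(M)=\mathrm{THH}(A;M^{\otimes_Am})=\big|[j]\mapsto N(M\otimes A^{\otimes j})\big|.$$
The tensor factors are arranged around a circle, and the face maps multiply neighbours. Equivalently,
$$\Theta^A(M)=(NA)^\tau\otimes_{N(A\otimes A^{op})}NM,$$
where $\tau$ twists one action by the generator of $C_m$. Edgewise subdivision gives
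$$\Theta^A(V\otimes A)\simeq NV\otimes X(A).\tag{4.1}$$

For an $(A,B)$-bimodule $P$ and a $(B,A)$-bimodule $Q$ there is the trace equivalence
$$\Theta^A(P\otimes_BQ)\simeq\Theta^B(Q\otimes_AP).\tag{4.2}$$
Indeed, both sides realize the bisimplicial $C_m$-spectrum $N(P\otimes B^{\otimes i}\otimes Q\otimes A^{\otimes j})$.

In the Real setting put $N=N_e^G$ instead. Let $H_0$ and $H_1$ be the two reflection subgroups with adjacent axes that generate $\Gamma_m$, each identified with $G$. For a right $NA$-module $L$ and a left $NA$-module $M$, define
$$\Theta^A(L,M)=N_{H_0}^{\Gamma_m}L\otimes_{N_e^{\Gamma_m}A}N_{H_1}^{\Gamma_m}M.$$
A ring $R$ with anti-involution is a left and a right $NR$-module. The double coset formula [AKGH, Theorem 1.3] states that
$$\Theta^R(R,R)\simeq X(R)\quad\text{as genuine }\Gamma_m\text{-spectra}.\tag{4.3}$$

For an $(A,B)$-bimodule $P$ and a left $NB$-module $M$, associativity of tensor products gives
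$$\Theta^A(L,NP\otimes_{NB}M)\simeq\Theta^B(L\otimes_{NA}NP,M).\tag{4.4}$$

**Lemma 4.1.**

1. *The bimodules $M$ with $\Theta^A(M)\in\mathcal T$ form a thick subcategory. The same holds for $\Theta^A(L,M)$ in each variable separately.*
2. *Let $B$ be a finite pointed simplicial set, and let $\Omega$ be a $\Gamma_m$-set on which $C_m$ acts transitively. For any $\Gamma_m$-spectrum $Y$, we have $B^{\wedge\Omega}\otimes Y\in\mathcal T$ if and only if $B\otimes Y\in\mathcal T$.*

*Proof.* (1) The relevant norm is a tensor power indexed by $\Omega=C_m$ or $\Omega=\Gamma_m/H_i$. A cofibre sequence $M'\to M\to M''$ gives a finite filtration of the norm of $M$ by modules [HHR, §A.3.4]. Its layers are the indexed sums
$$\bigoplus_{J\subset\Omega,\ |J|=j}(M'')^{\otimes J}\otimes(M')^{\otimes(\Omega\setminus J)}.$$
The two extreme layers are the norms of $M'$ and $M''$.

No proper nonempty subset of $\Omega$ is stable under $C_m$. So every other layer is a sum of modules induced from subgroups not containing $C_m$. Relative tensor products commute with induction. Hence $\Theta$ takes cofibre sequences to cofibre sequences modulo $\mathcal I_m$. It also preserves retracts and zero objects.

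(2) The diagonal $B\to B^{\wedge\Omega}$ is the inclusion of the $C_m$-fixed subcomplex. So the suspension spectrum of its cofibre lies in the tensor ideal $\mathcal I_m$. ∎

After suspending, we may assume that the type $n+1$ spectrum $V$ is the suspension spectrum of a finite pointed simplicial set.

### The classical setting

**Proposition 4.2.** *Let $R$ be regular of height $\le n$. In case (F) assume $X_0\in\mathcal T$. In case (N) assume $X(\pi_0R)\in\mathcal T$. Then $V\otimes X(R)\in\mathcal T$.*

*Proof.* By (4.1) and Lemma 4.1(2), it suffices to show that $\Theta^R(V\otimes R)\in\mathcal T$. We use Lemma 4.1(1) repeatedly.

*Case (F).* The bimodule $V\otimes R$ is $\pi$-finite. So it is a finite extension of shifts of finite simple $\pi_0R$-bimodules killed by $p$.

The radical of the finite ring $\pi_0R/p$ is nilpotent, so it kills each such bimodule on both sides. The ring $k\otimes_{\mathbb F_p}k^{op}$ is semisimple. Hence each of these simple bimodules is a summand of $k\otimes_{\mathbb F_p}k$. By (4.2),
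$$\Theta^R(k\otimes_{\mathbb F_p}k)\simeq\Theta^{\mathbb F_p}(k\otimes_Rk).$$
Since $k$ is perfect over $R$, the spectrum $k\otimes_Rk$ is $\pi$-finite. As an $\mathbb F_p$-bimodule it is therefore a finite extension of shifts of $\mathbb F_p$. Finally, $\Theta^{\mathbb F_p}(\mathbb F_p)=X_0\in\mathcal T$.

*Case (N).* Put $A=\pi_0R$. Both $V\otimes R$ and $A\otimes_RA$ have finitely many nonzero homotopy groups. These are finitely generated $A$-modules on which the left and right actions agree. Since $A$ is regular, they have finite resolutions by finitely generated projective $A$-modules.

Thus $V\otimes R$ lies in the thick subcategory of $R$-bimodules generated by $A$. Likewise $A\otimes_RA$ lies in the thick subcategory of $A$-bimodules generated by $A$. The claim follows from $\Theta^R(A)\simeq\Theta^A(A\otimes_RA)$ and $\Theta^A(A)=X(A)$. ∎

### The Real setting

**Lemma 4.3.** *Let $R$ be a connective $\mathbb E_1$-ring satisfying (F) at $p=2$.*

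1. *Every $\pi$-finite $NR$-module is a finite extension of shifts of finite discrete $Nk$-modules.*
2. *Every $\pi$-finite $N\mathbb F_2$-module lies in the thick subcategory generated by $\underline{\mathbb F}_2$ and $G_+\otimes\underline{\mathbb F}_2$.*
3. *If $L$ is a $\pi$-finite right $NR$-module, then $L\otimes_{NR}Nk$ is $\pi$-finite.*

*Proof.* (1) The ring $NR$ is connective. By Postnikov towers and composition series, it suffices to treat a finite simple module $S$ over the Green functor $\underline\pi_0NR$. Write $S^e=S(G/e)$.

If $S^e=0$, then $S$ is a finite simple module over $\pi_0\Phi^GNR=\pi_0R$. Hence it is a module over $k=\pi_0\Phi^GNk$.

Otherwise, by simplicity, $S$ embeds in the fixed point Mackey functor of $S^e$. A $G$-stable submodule $S'\subset S^e$ generates a subobject of $S$ with underlying group $S'$. So $S^e$ has no proper nonzero $G$-stable submodule.

The kernel of $\pi_0R\otimes\pi_0R\to k\otimes k$ is $G$-stable and acts nilpotently on $S^e$, so it acts by zero. The fixed point Mackey functor of $S^e$ is therefore a $\underline\pi_0Nk$-module. The map $\underline\pi_0NR\to\underline\pi_0Nk$ is surjective, since it is surjective on underlying and geometric $\pi_0$. So the subobject $S$ is also a $\underline\pi_0Nk$-module.

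(2) Apply the preceding analysis to $R=\mathbb F_2$. There are two simple modules. One is the Mackey functor $J$ with $J(G/G)=\mathbb F_2$ and $J(G/e)=0$. The other is the kernel of $\underline{\mathbb F}_2\to J$. The claim follows from the exact sequence
$$0\to\underline{\mathbb F}_2\to G_+\otimes\underline{\mathbb F}_2\to\underline{\mathbb F}_2\to J\to0.$$

(3) Let $P'\to P\to P''$ be a cofibre sequence of perfect $R$-modules. Then $NP$ has a filtration with layers $NP'$, $G_+\otimes(P'\otimes P'')$ and $NP''$. It follows that the norm of every perfect module, in particular $Nk$, lies in the thick subcategory generated by $NR$ and $G_+\otimes NR$. So $L\otimes_{NR}Nk$ lies in the thick subcategory of $G$-spectra generated by $L$ and $G_+\otimes L$. ∎

**Proposition 4.4.** *Let $R$ be as in Theorem C. If $X_0$ and $G_+\otimes X_0$ lie in $\mathcal T$, then so does $V\otimes V\otimes X(R)$.*

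*Proof.* Put $L=V\otimes R$. By (4.3) and Lemma 4.1(2), it suffices to show that $\Theta^R(L,V\otimes R)\in\mathcal T$. By Lemmas 4.1(1) and 4.3(1), we may replace the second variable by a finite discrete $Nk$-module $S$.

The $\mathbb F_2$-algebra $k$ is separable, so the bimodule $k$ is a retract of $k\otimes_{\mathbb F_2}k$. Taking norms, the bimodule $Nk$ is a retract of $Nk\otimes_{N\mathbb F_2}Nk$. Thus $S$ is a retract of $Nk\otimes_{N\mathbb F_2}S$. By (4.4),
$$\Theta^R(L,Nk\otimes_{N\mathbb F_2}S)\simeq\Theta^{\mathbb F_2}(L\otimes_{NR}Nk,\,S).$$

Both variables on the right are $\pi$-finite, by Lemma 4.3(3). By Lemma 4.3(2), we may replace each of them by $\underline{\mathbb F}_2$ or $G_+\otimes\underline{\mathbb F}_2$.

The norm of a finite $H_i$-set is a finite $\Gamma_m$-set. So, by (4.3), the result is a finite sum of spectra $(\Gamma_m/H)_+\otimes X_0$. Each summand is $X_0$, is $G_+\otimes X_0$, or lies in $\mathcal I_m$. ∎

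## 5. Proof of Theorem A

**Lemma 5.1.** *Let $Y$ be a $p$-local spectrum and $W$ a nonzero finite spectrum.*

1. *Suppose that $W\otimes Y$ is bounded above and that $T(i)\otimes Y=0$ for all $i\ge r$. Then $U\otimes Y$ is bounded above for every finite $U$ of type $\ge r$.*
2. *If $Y$ is bounded below and $W\otimes Y$ is degreewise finite, then $Y/p$ is degreewise finite.*

*Proof.* (1) By the thick subcategory theorem [HS], the finite spectra $U$ with $U\otimes Y$ bounded above are those of type $\ge h$, for some finite $h$.

Suppose $h>r$. Choose $U$ of type $h-1$ with a $v_{h-1}$-self map $v$. Since $U/v\otimes Y$ is bounded above, $v$ acts bijectively on $\pi_j(U\otimes Y)$ for large $j$. For these $j$,
$$\pi_j(U\otimes Y)\cong\pi_j(v^{-1}U\otimes Y)=0.$$
This contradicts the definition of $h$.

(2) The mod $p$ homology of $W\otimes Y$ is of finite type. By the Künneth formula, so is that of $Y$. The claim follows because $Y$ is bounded below. ∎

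We also use purity [LMMT, CMNN], in the following form. If $i\geq2$ and a ring spectrum $R$ is both $T(i)$-acyclic and $T(i-1)$-acyclic, then $K(R)$ is $T(i)$-acyclic. If $R$ is connective, then so is $\mathrm{TC}(R)$, because the trace is then a $T(i)$-equivalence [LMMT].

*Proof of Theorem A.* We first find a finite spectrum $V'$ of type $n+1$ such that $V'\otimes X(R)$ is good for both $m=p$ and $m=p^2$.

In case (F), take $V'=V$, by Lemma 2.3 and Proposition 4.2.

In case (N), put $A=\pi_0R$. Under the hypotheses on $A$ in (N), Mathew proves that the Frobenius of $\mathrm{THH}(A)/p$ has bounded above fibre [Ma, Corollary 5.3]. So $X(A)/p$ is good for $m=p$.

Case (F) applied to $\mathbb Z$ shows that $X(\mathbb Z)^{tC_p}/p$ is nilpotent on $C_p$. Since $X(A)^{tC_p}$ is a module over $X(\mathbb Z)^{tC_p}$, the spectrum $X(A)^{tC_p}/p$ is a retract of $X(\mathbb Z)^{tC_p}/p\otimes X(A)^{tC_p}$. So $X(A)/p$ is also good for $m=p^2$. Now apply Proposition 4.2 with $\mathcal T=\{Y: Y/p\text{ is good}\}$, and take $V'=V/p$.

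Statement (1) follows from goodness for $m=p$ and the thick subcategory theorem.

By Theorem 3.1, $W\otimes V'\otimes\mathrm{TC}(R)$ is bounded above for some nonzero finite $W$. The ring $R$ is $T(i)$-acyclic for $i\ge n+1$. By purity, $\mathrm{TC}(R)$ is $T(i)$-acyclic for $i\ge n+2$. So Lemma 5.1(1) shows that $\mathrm{TC}(R)$ is asymptotically $L_{n+1}^f$-local.

In case (F), apply Proposition 4.2 again, with $m=p$ and
$$\mathcal T_{\mathrm{fin}}=\{Y:\ \Phi^{C_p}Y\text{ and }Y^{tC_p}\text{ are degreewise finite}\}.$$
This contains $\mathcal I_p$, and it contains $X_0$ by Proposition 2.1(1). So the last clause of Theorem 3.1 applies. By Lemma 5.1(2), $\mathrm{TC}(R)/p$ is degreewise finite. This proves (2).

For (3), the fibre of $K(R)/p\to\mathrm{TC}(R)/p$ depends only on $\pi_0R$ [DGM]. For a $p$-complete commutative ring $A$, this fibre is bounded above provided that $A/p$ has finite Krull dimension and its residue fields have bounded $p$-rank [CMM, Theorem C]. These conditions hold in both cases.

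In case (F), henselian rigidity [CMM, Theorem A] identifies the fibre with the one for $k$. As $k$ is a finite product of finite fields, that fibre is $\pi$-finite. ∎

## 6. Proof of Theorem B

### Lubin–Tate theory

Let $e=\tau_{\ge0}E_n$. Then $\pi_*e=A[u]$, where $|u|=2$, $A=W(\kappa)[[u_1,\dots,u_{n-1}]]$, and $\kappa$ is the given perfect field. The ring $A$ satisfies the conditions in (N), and $A=e/u$ is a perfect $e$-module.

If $V$ has type $n+1$, then $V\otimes E_n=0$. So $V\otimes e\simeq\Sigma^{-1}V\otimes\tau_{<0}E_n$ is bounded above. Thus $e$ and $A$ are both regular of height $\le n$.

By Theorem A(3), $K(e)$ and $K(A)$ are asymptotically $L_{n+1}^f$-local. Blumberg–Mandell and Barwick–Lawson [BM, BL] give a cofibre sequence
$$K(A)\to K(e)\to K(E_n).$$
Hence $K(E_n)$ is asymptotically $L_{n+1}^f$-local. Since $V/v\otimes K(E_n)$ is then bounded above, $v$ acts bijectively on $\pi_*(V\otimes K(E_n))$ in high degrees. This proves (1). ∎

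### The $K(1)$-local sphere

**Lemma 6.1.** *In the classical setting, $\Theta^{\mathbb F_p}(M)$ is good for every bounded $\mathbb F_p$-bimodule $M$.*

*Proof.* By Lemma 4.1(1) we may take $M=\bigoplus_I\mathbb F_p$ for a set $I$. Then $\Theta^{\mathbb F_p}(M)=(I^m)_+\otimes X_0$. This is the sum of $Y=\bigoplus_IX_0$ and an object of $\mathcal I_m$. For $m=p^2$, Lemma 2.3 applies.

Let $m=p$. For $\mathbb Z$-modules with circle action, $(-)^{tC_p}\simeq(-)^{t\mathbb T}/p$. The class $\mu$ lifts to $X_0^{h\mathbb T}$, and its image in $X_0^{t\mathbb T}$ is $p$ times a unit [NS, §IV.4]. So $Y^{tC_p}\simeq(Y/\mu)^{t\mathbb T}$, naturally in the $X_0$-module $Y$.

Now $X_0/\mu=\mathbb F_p$, and the Tate construction commutes with uniformly bounded sums. Hence $\delta(Y)=\bigoplus_I\delta(X_0)$, which is bounded above. ∎

Let $B$ be one of the following rings with $\mathbb Z$-action: $\ell_p$ for $p$ odd or $\mathrm{ko}_2$ for $p=2$, with the Adams operation $\Psi^{1+p}$; or $\mathbb Z_p$ with the trivial action. Put $R=B^{h\mathbb Z}$. In the first two cases $R$ is called $j_\zeta$.

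In each case there is a finite spectrum $V$ with $V\otimes B\simeq\mathbb F_p$; see [Le, §2]. So there is a fibre sequence of $R$-modules
$$V\otimes R\to\mathbb F_p\xrightarrow{x}\mathbb F_p,$$
where $x$ is the generator of the action minus the identity. The map $x$ is zero on homotopy groups, so $x^{-1}\mathbb F_p=0$.

It follows that $1\otimes x$ acts locally nilpotently on $\pi_*(\mathbb F_p\otimes_R\mathbb F_p)$. The fibre of $1\otimes x$ is $V\otimes\mathbb F_p$, so it acts bijectively outside finitely many degrees. Therefore $\mathbb F_p\otimes_R\mathbb F_p$ is bounded.

By (4.2) and Lemma 6.1, $\Theta^R(\mathbb F_p)\simeq\Theta^{\mathbb F_p}(\mathbb F_p\otimes_R\mathbb F_p)$ is good. By the fibre sequence, (4.1) and Lemma 4.1, so is $V\otimes X(R)$. The underlying spectrum of $V\otimes X(R)$ is built from two shifts of $\mathrm{THH}(\mathbb F_p;\mathbb F_p\otimes_R\mathbb F_p)$, so it is bounded below. Theorem 3.1 now shows that $\mathrm{TC}(R)$ is bounded above after tensoring with some nonzero torsion finite spectrum.

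Levy [Le, Theorem A] gives an equivalence and a cofibre sequence
$$K(j_\zeta)\simeq K(\mathbb Z_p)\times_{\mathrm{TC}(\mathbb Z_p^{h\mathbb Z})}\mathrm{TC}(j_\zeta),\qquad K(j_\zeta)\to K(L_{K(1)}\mathbb S)\to\Sigma K(\mathbb F_p),$$
which we use after $p$-completion. Theorem A covers $K(\mathbb Z_p)$, and $K(\mathbb F_p)/p\simeq\mathbb F_p$. So $W\otimes K(L_{K(1)}\mathbb S)$ is bounded above for some nonzero finite $W$.

By purity, $K(L_{K(1)}\mathbb S)$ is $T(i)$-acyclic for $i\ge3$. Lemma 5.1(1) proves (2). ∎

## 7. Proof of Theorem C

We use the following theorem of Dotto–Moi–Patchkoria [DMP, Theorem A]. Let $R$ be a connective ring spectrum with anti-involution, and put
$$Q=\Phi^G\mathrm{THR}(R)\simeq\Phi^GR\otimes_R\Phi^GR.$$
Then $Q$ is a genuine $C_2$-spectrum with $\Phi^{C_2}Q\simeq Q$. Modulo $2$, the spectrum $\Phi^G\mathrm{TCR}(R)$ is the equalizer of two maps $Q^{C_2}\to Q$.

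The cofibre sequence $Q_{hC_2}\to Q^{C_2}\to Q$ therefore gives, for $i\geq1$,
$$T(i)\otimes\Phi^GR=0\ \Longrightarrow\ T(i)\otimes\Phi^G\mathrm{TCR}(R)=0.\tag{7.1}$$

**Proof of (1).** By Lemma 2.3 and Proposition 4.4, $V\otimes V\otimes X(R)$ is good for $m=p$ and for $m=p^2$. The case $m=p$ and the thick subcategory theorem give (1).

**Proof of (2).** Proposition 4.4 also applies to the category $\mathcal T_{\mathrm{fin}}$ of §5. So Theorem 3.1 gives a nonzero torsion finite spectrum $W$ such that $W\otimes\mathrm{TCR}(R)$ is bounded above and degreewise finite. Put $Y=U\otimes\mathrm{TCR}(R)$. Then $W\otimes Y$ has the same two properties.

We claim that the underlying spectrum $Y^e$ and the fixed points $Y^G$ are $T(i)$-acyclic for all $i\ge0$.

- The spectrum $U^e$ is $T(i)$-acyclic for $i\le n+1$. By purity, $\mathrm{TC}(R)$ is $T(i)$-acyclic for $i\ge n+2$. This proves the claim for $Y^e$.
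- The type of $\Phi^GU$ is at least the type of $U^e$ minus one [BS]. So $\Phi^GU$ is $T(i)$-acyclic for $i\le n$.
- The spectrum $\Phi^GR$ is a module over $\Phi^GNR\simeq R^e$, so it is $T(i)$-acyclic for $i\ge n+1$. By (7.1), so is $\Phi^G\mathrm{TCR}(R)$.

Thus $\Phi^GY$ is $T(i)$-acyclic for all $i$. The cofibre sequence $(Y^e)_{hG}\to Y^G\to\Phi^GY$ proves the claim.

Lemma 5.1(1) with $r=0$ now shows that $Y^e$ and $Y^G$ are bounded above. They are bounded below, because $\mathrm{TCR}(R)$ is the completion of the fibre of a self map of a sequential limit of connective $G$-spectra. They are killed by a power of $2$, because $U$ is. By Lemma 5.1(2) they are $\pi$-finite.

**Proof of (3).** Let $F$ be the fibre of $\mathrm{TCR}(R)^G\to\mathrm{TC}(R)^{hG}$. Let $U$ have type $n+2$ and trivial action. By (2), both source and target become bounded above after tensoring with $U$. So $U\otimes F$ is bounded above.

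The Tate square identifies $F$ with the fibre of $\Phi^G\mathrm{TCR}(R)\to\mathrm{TC}(R)^{tG}$. The functor $\mathrm{THR}$ is symmetric monoidal and $\mathrm{TCR}$ is lax monoidal. So both of these terms are modules over $\Phi^G\mathrm{TCR}(\mathrm{MU}_{\mathbb R})$.

Since $\Phi^G\mathrm{MU}_{\mathbb R}=\mathrm{MO}$, this ring is $T(i)$-acyclic for all $i\ge1$, by (7.1). Hence so is $F$. By Lemma 5.1(1) with $r=1$, the spectrum $F/2$ is bounded above. Since $F$ is $2$-complete, $F$ is bounded above.

**The case of $\mathrm{BP}_{\mathbb R}\langle n\rangle$.** Let $R=\mathrm{BP}_{\mathbb R}\langle n\rangle$. It is the quotient of $\mathrm{MU}_{\mathbb R(2)}$ by polynomial generators in all degrees $j\rho$ with $j\notin\{1,3,\dots,2^n-1\}$, where $\rho$ is the regular representation of $G$. It admits an $\mathbb E_\sigma$-$\mathrm{MU}_{\mathbb R}$-algebra structure by [QZ, Theorem A]. Fix any such structure.

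For $1\le i\le n$, let $\bar v_i\in\pi^G_{(2^i-1)\rho}\mathrm{MU}_{\mathbb R}$ be the coefficient of $x^{2^i}$ in the $2$-series. These classes are $2$-local polynomial generators in the remaining degrees. By [HK, HHR],
$$R/(2,\bar v_1,\dots,\bar v_n)\simeq H\underline{\mathbb F}_2.$$
On underlying spectra, this exhibits $\mathbb F_2$ as a perfect $R^e$-module. So (F) holds.

Let $V$ have type $n+1$. For $1\le i\le n$ we have $V\otimes\mathrm{MU}_{\mathbb R}[\bar v_i^{-1}]=0$. Its underlying spectrum vanishes because $V$ has type greater than $i$. Its geometric fixed points vanish because the $2$-series of $\mathrm{MO}$ is zero.

So, for large $j$, each of $2^j,\bar v_1^{\,j},\dots,\bar v_n^{\,j}$ acts by zero on the $\mathrm{MU}_{\mathbb R}$-module $V\otimes\mathrm{MU}_{\mathbb R}$. Hence $V\otimes R$ is a retract of $V\otimes R/(2^j,\bar v_1^{\,j},\dots,\bar v_n^{\,j})$. The latter is a finite extension of $\rho$-multiple suspensions of $V\otimes H\underline{\mathbb F}_2$, so it is $\pi$-finite. Thus $R$ satisfies all the hypotheses of Theorem C. ∎
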